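\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Zd}{{\mathbb Z}^d}
\newcommand{\Rd}{{\mathbb R}^d}
\newcommand{\mL}{{\mathbb L}}
\newcommand{\mE}{{\mathbb E}}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cS}{{\cal S}}
\newcommand{\bm}{{\bf m}}
\newcommand{\pc}{p_{\rm c}}
\newcommand{\Exp}[1]{\langle #1\rangle}
\newcommand{\veee}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\lra}{\leftrightarrow}

\title{Gaussian asymptotics for all symmetric finite-range\\
Ising ferromagnets above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Above four dimensions, the critical two-point function of a short-range Ising
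ferromagnet is expected to behave like a random-walk Green's function, whatever
the details of the interaction. Previous results in this direction need either
reflection positivity or a small parameter. In this paper, we show that neither
is necessary: for every translation-invariant, $\Zd$-symmetric, finite-range
ferromagnet with $d>4$, the critical two-point function is asymptotic to
$A|x|^{2-d}$. The main step is to show that the two-point function, which in
general is not reflection positive, becomes so at large distances, up to an
error that is smaller by a power of the distance. As a result, the critical spin
field of each of these models converges to the Gaussian free field, and the
correlation length diverges with exponent $1/2$.
\end{abstract}

\tableofcontents

\section{Introduction and results}

\subsection{Model and the motivation}
Let each site $x$ of a finite set $\Lambda\subset\Zd$ carry a spin
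$\varphi_x=\pm1$. We write $\Exp{\cdot}_{p;\Lambda}$ for the average with weight
$\exp(p\sum_{\{x,y\}\subset\Lambda}J_{x,y}\varphi_x\varphi_y)$, where $p\ge0$ is
the inverse temperature. Pairs with $J_{x,y}>0$ are called bonds. Our only
assumption on the coupling is the following.
\begin{enumerate}
\item[(J)] $J_{x,y}=J_{o,y-x}\ge0$ and $J_{o,o}=0$, where $o$ is the origin. The
function $x\mapsto J_{o,x}$ has finite support and is invariant under
permutations and sign changes of the coordinates. The bonds connect $\Zd$.
\end{enumerate}
The two-point function, the susceptibility and the critical point are
\begin{align}
G_p(x)=\lim_{\Lambda\uparrow\Zd}\Exp{\varphi_o\varphi_x}_{p;\Lambda},&&
\chi_p=\sum_xG_p(x),&& \pc=\sup\{p:\chi_p<\infty\}.
\end{align}
For $d\ge2$ we have $\pc\in(0,\infty)$. For $p<\pc$ the Gibbs state is unique and
$G_p$ decays exponentially \cite{abf}. Also $G_p(x)\uparrow G_{\pc}(x)$ as
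$p\uparrow\pc$, by monotonicity.

Universality predicts that, for every such $J$ and every $d>4$,
\begin{align}\label{asy}
G_{\pc}(x)=\frac{A+o(1)}{|x|^{d-2}}\qquad\text{as }|x|\uparrow\infty,
\end{align}
with $A\in(0,\infty)$. Already the upper bound in \eqref{asy} has strong
consequences. It gives the bubble condition $\sum_xG_{\pc}(x)^2<\infty$, which
implies \cite{a82,abf,af,ag}
\begin{align}\label{mf}
\chi_p\asymp(\pc-p)^{-1},&& M^+_p\asymp(p-\pc)^{1/2},&&
M_{\pc,h}\asymp h^{1/3}
\end{align}
near the critical point. Here $M_{p,h}$ is the magnetization in a field $h>0$,
and $M_p^+$ is its limit as $h\downarrow0$.

There are two established routes towards \eqref{asy}. The first is reflection
positivity. For the nearest-neighbor model it gives the upper bound
\cite{fss,sok}, and Duminil-Copin and Panis \cite{dp} proved a lower bound of the
same order for all $d>4$. But reflection positivity is an algebraic property of
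the coupling, and a typical $J$ satisfying (J) does not have it.

The second route is perturbative. Sakai \cite{s07} derived a lace expansion and
obtained \eqref{asy} for the nearest-neighbor model with $d\gg4$ and for
sufficiently spread-out models with $d>4$; see \cite{s22} for a correction of the
diagrammatic bounds. The recent random-walk method of Duminil-Copin, Markar,
Panis and Slade \cite{dmps} also needs a small parameter. It is predicted in
\cite{s07} that \eqref{asy} holds for every symmetric finite-range model with
$d>4$, and that the expansion would prove it when the coordination number is
large. We prove \eqref{asy} with no condition on the coordination number.

\subsection{Main results}
We always assume (J). Constants $C,c\in(0,\infty)$, including those implicit in
$O(\cdot)$, depend only on $d$ and $J$ unless otherwise indicated. Let
$\veee{x}=|x|\vee1$. Our starting point is an infrared bound in $x$-space.

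\begin{prp}\label{prp:ir}
Let $d\ge3$. Then $G_p(x)\le C\veee{x}^{2-d}$ for all $p\le\pc$ and $x\in\Zd$.
\end{prp}

To state the key proposition, let $\cN$ consist of the vectors $\pm e_i$ and
$\pm e_i\pm e_j$ $(i\ne j)$. Given $n\in\cN$, we call $n\cdot x$ the
\emph{height} of $x$, and define the layers and the reflection
\begin{align}
\mL_j=\{x\in\Zd:n\cdot x=j\},&&\theta x=x-\frac{2\,n\cdot x}{|n|^2}\,n.
\end{align}
The map $\theta$ preserves $\Zd$ and $J$, and fixes every site of the
\emph{mirror} $\mL_0$. Fix an integer $r$ such that no bond changes the height by
more than $r$, for any $n\in\cN$. Reflection positivity of the two-point function
would mean that $G_p(x-\theta y)$ is a Gram matrix for $x,y$ of positive height.
We show that this is almost true.

\begin{prp}[Asymptotic reflection positivity]\label{prp:rp}
Let $d>4$, $n\in\cN$ and $p\in[\pc/2,\pc)$. There are vectors $U_x$ in a real
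Hilbert space and numbers $\lambda_m\ge0$ such that, for $x\in\mL_m$,
$y\in\mL_{m'}$ and $m,m',L>r$,
\begin{align}\label{rp}
0\le G_p(x-\theta y)-(U_x,U_y)\le\lambda_m\lambda_{m'},&&
\sum_{i\ge L}\lambda_i^2\le CL^{5/2-d}.
\end{align}
\end{prp}

At heights of order $L$, the error in \eqref{rp} is on average $O(L^{3/2-d})$,
while the expected size of $G_{\pc}$ is $L^{2-d}$. This gain is enough for our
main theorem.

\begin{thm}\label{thm:main}
Let $d>4$, and let $J$ be any coupling satisfying {\rm(J)}. Then \eqref{asy}
holds for some $A=A(d,J)\in(0,\infty)$.
\end{thm}

\begin{cor}\label{cor}
Under the same assumptions, \eqref{mf} holds, and so do the following.
\begin{enumerate}[(i)]
\item At $p=\pc$, the variables $L^{-(d+2)/2}\sum_xf(x/L)\varphi_x$,
$f\in C_c(\Rd)$, converge jointly in law as $L\uparrow\infty$ to the centered
Gaussian field with covariance $A|\xi-\xi'|^{2-d}$.
\item For $p\in[\pc/2,\pc)$,
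\begin{align}
G_p(x)&\le C\veee{x}^{2-d}e^{-c\sqrt{\pc-p}\,|x|}&&(x\in\Zd),\\
G_p(x)&\ge c\veee{x}^{2-d}&&\big(|x|\le c/\sqrt{\pc-p}\,\big).
\end{align}
\end{enumerate}
\end{cor}

We do not use the lace expansion. We condition on the spins in the mirror, and
$U_x$ is the conditional mean of $\varphi_x$. For nearest-neighbor bonds this is
the classical proof of reflection positivity. For longer bonds a correlation
across the mirror remains. It is nonnegative by the FKG inequality, which
suffices for Proposition~\ref{prp:ir}. To show that it is small, we decompose the
two-point function into nonnegative rank-one terms using random currents, and
deduce half-space estimates.

Several ingredients come from earlier work. Lemma~\ref{lmm:mms} is the
finite-range Messager--Miracle-Sol\'e inequality of Aizenman, Duminil-Copin,
Tassion and Warzel \cite[Appendix~A]{adtw}, and Lemma~\ref{lmm:second} comes from
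an estimate of Aizenman and Duminil-Copin \cite{ad}; we include proofs. We also
use an inequality of Ding, Song and Sun \cite{dss}. The idea of removing the
current cluster of a hyperplane, whose density is small enough when $d>4$, is
from \cite{dp}. That reflection positivity in coordinate and diagonal planes
forces rotation invariance was shown by Qiu \cite{q} in three dimensions, by
analytic continuation in the angle. Section~\ref{ss:ident} exploits the same two
families of planes through a concavity argument.

In contrast to \cite{s07}, we obtain no rate for the $o(1)$ term in \eqref{asy},
and no pointwise infrared bound in $k$-space. The lattice symmetry in (J) is
essential to our method.

\subsection{Organization}
Section~\ref{s:ir} contains the proof of Proposition~\ref{prp:ir}. In
Section~\ref{s:red}, we reduce all the other results to two half-space estimates
(Proposition~\ref{prp:half}) and a second-moment inequality
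(Lemma~\ref{lmm:second}). These are proved in Section~\ref{s:half}.

Unless stated otherwise, we fix $p\in[\pc/2,\pc)$, drop it from the notation, and
let $\Exp{\cdot}$ be the Gibbs state. For any $\Lambda\subset\Zd$, we denote by
$G_\Lambda(x,y)$ the two-point function on $\Lambda$ with free boundary
condition, taken to be zero unless $x,y\in\Lambda$. It increases with $\Lambda$,
and $G(x,y)=G(x-y)$ is its value for $\Lambda=\Zd$. We write
$\varphi(f)=\sum_xf(x)\varphi_x$, $f^v(x)=f(x-v)$ and
$K(f,g)=\sum_{x,y}f(x)K(x,y)g(y)$ for a kernel $K$, identifying a set with its
indicator. Finally, $\chi_p(N)=\sum_{\|x\|_\infty\le N}G_p(x)$.

\section{Infrared bound in $x$-space}\label{s:ir}

\subsection{Conditioning on a mirror}
Fix $n\in\cN$, let $\cF$ be generated by the spins in $\mL_0$, and define
\begin{align}
U_x=\Exp{\varphi_x\,|\,\cF},&&R(x,y)=G(x,y)-\Exp{U_xU_y}.
\end{align}
Thus $R$ is the mean conditional covariance, and is positive semidefinite. The
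FKG inequality holds conditionally on finitely many spins, hence conditionally on
$\cF$ by martingale convergence. In particular $R(x,y)\ge0$. Since $\theta$
preserves the state and fixes $\mL_0$ pointwise, $U_{\theta x}=U_x$. Therefore
\begin{align}\label{split}
G(x-\theta y)=\Exp{U_xU_y}+R(x,\theta y).
\end{align}

\begin{lmm}\label{lmm:double}
Let $f$ have finite support contained in $\mL_j$.
\begin{enumerate}[(i)]
\item $R(f,f)\le C_j\|f\|_2^2$, where $C_j$ depends only on $j,d,J$.
\item Let $f\ge0$ and $D_f(m)=\Exp{(\varphi(f)-\varphi(f^{mn}))^2}$. Then, for
all $m,k\ge1$,
\begin{align}\label{double}
D_f(2m)\le2D_f(m),&&D_f(2^k)\le C2^k\|f\|_2^2.
\end{align}
\end{enumerate}
\end{lmm}

\begin{proof}
(i) As $R(x,y)\ge0$, we may assume $f\ge0$. Consider the seminorm
$\|F\|_R=\Exp{{\rm Var}(F|\cF)}^{1/2}$, which is at most the $L^2$ norm. The mean
of $\varphi_v$ given all other spins is $T_v=\tanh(p\sum_wJ_{v,w}\varphi_w)$.
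Hence $\varphi_v-T_v$ and $\varphi_w-T_w$ are orthogonal unless $v=w$ or
$\{v,w\}$ is a bond, and
\begin{align}
\Big\|\sum_vf(v)T_v\Big\|_R\le\|\varphi(f)\|_R+C\|f\|_2.
\end{align}
If $J_{o,b}>0$, then $T_v-c\varphi_{v+b}$ is an increasing function of the spins
for a suitable $c>0$. By the conditional FKG inequality, the left-hand side is
therefore at least $c\|\varphi(f^b)\|_R$. So a bound of the form (i) passes from
$f$ to $f^b$. It is trivial on $\mL_0$, and the bonds connect $\Zd$. This proves
(i).

(ii) By translation invariance we may take $j=0$. The functions $f^{\pm mn}$ are
mirror images, so that $\varphi(f^{mn})$ and $\varphi(f^{-mn})$ have the same
conditional mean. Hence
\begin{align}
D_f(2m)=2R(f^{mn},f^{mn})-2R(f^{mn},f^{-mn})\le2R(f^{mn},f^{mn}).
\end{align}
The right-hand side is at most $2D_f(m)$, because $\varphi(f)$ is
$\cF$-measurable. For $m=1$ it is at most $C\|f\|_2^2$, by (i). Iteration gives
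the second inequality in \eqref{double}.
\end{proof}

\subsection{From averaged to pointwise bounds}
We recall the random-current representation \cite{a82}. A current $\bm$ on a
finite $\Lambda$ assigns an integer $m_b\ge0$ to each bond and has weight
$\prod_b(pJ_b)^{m_b}/m_b!$. Its sources are the sites $v$ at which
$\sum_{b\ni v}m_b$ is odd. If $Z^{x,y}$ is the total weight of the currents with
source set $\{x\}\triangle\{y\}$, then $G_\Lambda(x,y)=Z^{x,y}/Z^{x,x}$. Bonds
with $m_b>0$ are called open.

\begin{lmm}\label{lmm:mms}
For $n\in\cN$, $z\in\Zd$ and every integer $t\in[0,n\cdot z]$, we have
$G(z)\le C\,G(z-2tn/|n|^2)$.
\end{lmm}

\begin{proof}
After a translation, the claim is that $G(x,\theta y)\le CG(x,y)$ for $x,y$ of
nonpositive height. We may assume that both heights are negative. We work in a
$\theta$-symmetric finite $\Lambda$ in which every site with $|n\cdot u|\le r$ is
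joined to $\mL_0$ by a path of at most $C$ bonds. Such sets exhaust $\Zd$: add
short paths and their images to a symmetric box. Let $E$ be the event that an
open path joins $\theta y$ to $\mL_0$.

First we show $Z^{x,\theta y}\le CZ^{x,\theta y}[E]$. If $\bm\notin E$ has
sources $x$ and $\theta y$, the cluster of $\theta y$ contains $x$, and so
contains a site with $|n\cdot u|\le r$. Choose a short path $S$ from that site to
$\mL_0$, and replace every zero current on $S$ by 2. The result $\bm'$ lies in
$E$, has the same sources, and has at least $c$ times the weight of $\bm$.

Suppose that $\bm_1,\bm_2\notin E$ give the same $\bm'$ through vertex-disjoint
paths $S_1,S_2$. Then $S_2$ is open in $\bm_1$, so it avoids the $\bm_1$-cluster
of $\theta y$. That cluster and $S_1$ are then both open in $\bm_2$, which
contradicts $\bm_2\notin E$. Thus the paths of any two preimages intersect, and
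the number of preimages is bounded. This proves the first claim.

Next we show $Z^{x,\theta y}[E]\le Z^{x,y}$. Fix the total current on each
$\theta$-orbit of bonds. If an orbit $\{b,\theta b\}$ of size two has total $N$,
the weights count the ways of assigning $N$ labeled edges to $b$ or $\theta b$.
Suppose that $\theta y$ is joined to $\mL_0$ by a path whose bonds lie in orbits
of positive total, as is the case on $E$. Choose a shortest such path, depending
only on the totals. No two of its sites are mirror images, since otherwise
reflecting its final part would shorten it. Its bonds therefore lie in distinct
orbits of size two. Reassign the first edge in each of these orbits. This is an
involution that changes the source set by $\{y,\theta y\}$, which proves the
second claim. Now let $\Lambda\uparrow\Zd$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:ir}]
Let $L\ge2$ be a power of 2, let $Q_L=[0,L)^d\cap\Zd$ and
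$\bar\varphi_L=L^{-d}\varphi(Q_L)$. Applying \eqref{double} with $n=e_i$ to each
of the $L$ layers of $Q_L$, we obtain
\begin{align}
\|\varphi(Q_L)-\varphi(Q_L+Le_i)\|_{L^2}\le CL\,(L\cdot L^{d-1})^{1/2}.
\end{align}
Hence $\|\bar\varphi_L-\bar\varphi_{2L}\|_{L^2}\le CL^{(2-d)/2}$. Since
$\chi_p<\infty$, we have $\bar\varphi_L\to0$ in $L^2$ as $L\uparrow\infty$.
Summing over dyadic scales gives $\Exp{\bar\varphi_L^2}\le CL^{2-d}$ for $d\ge3$.
As $G\ge0$, it follows that $\chi_p(N)\le CN^2$ for all $N\ge1$.

By symmetry, take $x$ with nonnegative coordinates and $x_1=\|x\|_\infty=N$.
Using Lemma~\ref{lmm:mms} $d$ times, we have
\begin{align}
G(x)\le C\,G\Big(x-2t_1e_1-\sum_{i\ge2}t_i(e_1+e_i)\Big)
\qquad\Big(0\le t_1,\dots,t_d\le\frac N{4d}\Big).
\end{align}
These are at least $cN^d$ distinct points of $[-2N,2N]^d$, so that
$G(x)\le CN^{2-d}$. The bound extends to all $p\le\pc$ by monotonicity and
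left-continuity.
\end{proof}

\section{Gaussian asymptotics assuming half-space estimates}\label{s:red}
From now on $d>4$. For $x\in\mL_m$ and $B_m=\{u\in\Zd:\|u\|_\infty<m\}$, let
\begin{align}
\kappa_m^2=\sum_{u:\,1\le n\cdot u\le r}G_{\{n\cdot z>0\}}(x,u)^2,&&
\psi_p(m)=p\sum_{u\in B_m,\;v\notin B_m}G_{B_m}(o,u)\,J_{u,v}.
\end{align}
The following two statements are proved in Section~\ref{s:half}.

\begin{prp}\label{prp:half}
For $p\in[\pc/2,\pc)$, $n\in\cN$ and $L,N\ge1$,
\begin{align}\label{half}
\sum_{m\ge L}\kappa_m^2\le CL^{5/2-d},&&
\sum_{m=1}^N\psi_p(m)\le C\chi_p(2N)^{1/2}.
\end{align}
\end{prp}

\begin{lmm}\label{lmm:second}
For every $p>0$, $x\in\Zd$ and finitely supported $f\ge0$,
\begin{align}\label{second}
\Big(\sum_zf(z)G(x-z)G(z)\Big)^2\le2G(x)\sum_{z,w}f(z)f(w)\,G(x-w)G(w-z)G(z).
\end{align}
\end{lmm}

\subsection{Asymptotic reflection positivity and a lower bound}
We use \cite[Corollary~1.3]{dss}: in a finite ferromagnet with an arbitrary
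site-dependent external field, the covariance of two spins is at most their
two-point function in zero field. It yields a conditional version of the
Simon--Lieb inequality \cite{lieb,simon}.

\begin{lmm}\label{lmm:sl}
Let $\Lambda$ be disjoint from $\mL_0$. For $x\in\Lambda$ and $y\notin\Lambda$,
\begin{align}\label{sl}
R(x,y)\le p\sum_{u\in\Lambda,\;v\notin\Lambda}G_\Lambda(x,u)\,J_{u,v}\,R(v,y).
\end{align}
\end{lmm}

\begin{proof}
By the exponential decay of $G$, it suffices to treat finite $\Lambda$. Let $F$
be the mean of $\varphi_x$ given the spins outside $\Lambda$. These spins act on
$\Lambda$ as an external field, so $F$ extends smoothly to real values of them.
By \cite{dss},
\[
\frac{\partial F}{\partial\varphi_v}\le c_v\equiv
p\sum_{u\in\Lambda}G_\Lambda(x,u)J_{u,v}.
\]
Thus $\sum_vc_v\varphi_v-F$ is increasing, and its covariance with $\varphi_y$
given $\cF$ is nonnegative. Since $F$ and $\varphi_x$ have the same covariance
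with $\varphi_y$ given $\cF$, we obtain \eqref{sl}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:rp}]
By \eqref{split}, we have to bound $R(x,\theta y)$. Apply \eqref{sl} at $x$ with
$\Lambda=\{n\cdot z>0\}$, and then at $\theta y$ with $\Lambda=\{n\cdot z<-r\}$.
This gives $R(x,\theta y)\le R(g,g')$, where $g,g'\ge0$ are supported in
$\{|n\cdot z|\le r\}$ and satisfy $\|g\|_2\le C\kappa_m$ and
$\|g'\|_2\le C\kappa_{m'-r}$. By Lemma~\ref{lmm:double}(i) and the Schwarz
inequality, $R(g,g')\le C\|g\|_2\|g'\|_2$. Take
$\lambda_m=C(\kappa_m+\kappa_{m-r})$ and use \eqref{half}.
\end{proof}

The usual Simon--Lieb inequality is \eqref{sl} with $G$ in place of $R$, and
holds for all $p$ and all finite $\Lambda$. Iterating it shows that $\psi_p(m)<1$
implies exponential decay. As $\psi_p(m)$ is continuous in $p$, we must have
$\psi_{\pc}(m)\ge1$ for every $m$. Letting $p\uparrow\pc$ in \eqref{half}, we
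obtain
\begin{align}\label{lower}
\chi_{\pc}(2N)\ge cN^2\qquad(N\ge1).
\end{align}

\subsection{Regularity and scaling limits}
\begin{lmm}\label{lmm:reg}
Let $n\in\cN$ and $n\cdot z=3L\ge C$. Let $v$ be a positive integer multiple of
$n$ such that $t=n\cdot v$ is even and $t\le L/4$. Then, for $p\in[\pc/2,\pc]$,
\begin{align}
|G(z+v)-G(z)|&\le CL^{2-d}\big(t/L+L^{-1/4}\big),\label{d1}\\
|G(z+2v)-2G(z+v)+G(z)|&\le CL^{2-d}\big(t^2/L^2+L^{-1/2}\big).\label{d2}
\end{align}
\end{lmm}

\begin{proof}
We may assume $p<\pc$. Let $b_m=G(2mn/|n|^2)=O(m^{2-d})$. For $x\in\mL_m$,
\eqref{rp} gives $\|U_x\|^2\le b_m$ and
\begin{align}
\|U_{x+v}-U_x\|^2\le\delta_m^2\equiv b_{m+t}-2b_{m+t/2}+b_m
+2\lambda_m\lambda_{m+t}.
\end{align}
Let $\rho\ge0$ be smooth, supported in $[\frac12,3]$ and equal to 1 on $[1,2]$.
Moving the second difference from $b$ onto $\rho$, we obtain
\begin{align}\label{delta}
\sum_{L\le m\le2L}\delta_m^2\le\sum_m\rho(m/L)\,\delta_m^2
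\le CL^{3-d}\big(t^2/L^2+L^{-1/2}\big).
\end{align}
For each integer $m\in[L,2L]$, choose $x\in\mL_m$ and let $y=\theta(x-z)$. Then
$y$ has height $m'=3L-m\in[L,2L]$, and $x-\theta y=z$. Since $\theta v=-v$, the
differences in \eqref{d1} and \eqref{d2} are equal to
\[
(U_{x+v}-U_x,\,U_y)\qquad\text{and}\qquad(U_{x+v}-U_x,\,U_{y+v}-U_y),
\]
respectively, up to errors of size
$O((\lambda_m+\lambda_{m+t})(\lambda_{m'}+\lambda_{m'+t}))$. Average over $m$,
and use the Schwarz inequality, \eqref{delta} and \eqref{rp}.
\end{proof}

Until the end of Section~\ref{ss:ident}, we set $p=\pc$. Call a site even or odd
according to the sum of its coordinates. The vectors $2e_1$ and $e_1+e_i$
$(i\ge2)$ generate the even sites. Applying \eqref{d1} along them, after a
symmetry that makes $z_1=\|z\|_\infty$ and all $z_i\ge0$, we get
\begin{align}\label{equi}
|G(z')-G(z)|\le C|z|^{2-d}\Big(\frac{|z'-z|}{|z|}+|z|^{-1/4}\Big)
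\end{align}
whenever $z\ne o$ and $z'$ have the same parity and $|z'-z|\le c|z|$.

\begin{lmm}\label{lmm:limit}
Every sequence $L\uparrow\infty$ has a subsequence along which
$L^{d-2}G(\lfloor L\xi\rfloor)$ converges, locally uniformly on
$\Rd\setminus\{o\}$, to a continuous function $\Gamma(\xi)$.
\end{lmm}

\begin{proof}
By Proposition~\ref{prp:ir}, \eqref{equi} and the Arzel\`a--Ascoli theorem, we
get continuous subsequential limits on the even and on the odd sites separately.
Fix $\xi\ne o$, and let $a$ and $b$ be their respective values at $\xi$. We must
show $a=b$. By Griffiths' inequality $G(z\pm e_1)\ge G(e_1)G(z)$, either both
vanish or both are positive. We assume the latter.

Fix an integer $K$ and a small $\epsilon>0$, and take scales $L_1<\dots<L_{K+1}$
from the subsequence. Let $f=\sum_{k=1}^Kf_k$, where $f_k$ is constant on the
sites within distance $\epsilon L_k$ of $L_k\xi$, vanishes elsewhere, and has
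total mass $2L_k^{d-2}$. Let $x$ be an odd site nearest to $L_{K+1}\xi$. Multiply
\eqref{second} by $L_{K+1}^{2(d-2)}$, and send $L_1$ and all the ratios
$L_{k+1}/L_k$ to infinity.

Each $f_k$ puts asymptotically half of its mass on each parity. So, up to errors
that vanish with $\epsilon$, it contributes $2ab$ to the sum on the left. In the
sum on the right, let $z$ be at scale $L_k$ and $w$ at scale $L_l$. If $k<l$, the
four choices of parities contribute $3a^2b+b^3$, up to errors of the same kind.
If $k>l$, the contribution is $O((L_l/L_k)^{d-2})\to0$. If $k=l$, it is bounded
by a constant depending on $\epsilon$ and $\xi$. Divide by $K^2$, let
$K\uparrow\infty$ and then $\epsilon\downarrow0$. The result is
$4a^2b^2\le b(3a^2b+b^3)$, that is, $a\le b$.

With $x$ even, the same argument gives $(a^2+b^2)^2\le a(a^3+3ab^2)$, that is,
$b\le a$.
\end{proof}

From now on, $\Gamma$ is any such limit along powers of 2. It is symmetric under
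permutations and sign changes, and $0\le\Gamma(\xi)\le C|\xi|^{2-d}$. By
\eqref{lower} and dominated convergence, it is not identically zero.

Moreover, $\Gamma$ is reflection positive for every $n\in\cN$. Indeed, let
$f\in C_c(\{n\cdot\xi>0\})$ be real. For large $L$, \eqref{rp} gives, uniformly
in $p<\pc$ and hence at $\pc$,
\begin{align}
\sum_{x,y}f(x/L)f(y/L)\,G(x-\theta y)\ge
-\Big(\sum_x|f(x/L)|\lambda_{n\cdot x}\Big)^2\ge-C_fL^{d+3/2},
\end{align}
where the middle expression is used only for $p<\pc$. Dividing by $L^{d+2}$, we
conclude that
\begin{align}\label{limrp}
\iint f(\xi)f(\xi')\,\Gamma(\xi-\theta\xi')\,d\xi\,d\xi'\ge0.
\end{align}

\subsection{Convergence of the amplitude}
We next find a quantity that takes the same value for all the limits $\Gamma$.
Write points as $(t,y)$, with $y$ of dimension $d-1$, and let
$\zeta(y)=\prod_i(1-|y_i|)_+$.

\begin{lmm}\label{lmm:amp}
There is an $s\ge0$ such that, for every $\Gamma$ and every $t\in2^{\mathbb Z}$,
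\begin{align}\label{amp}
\lim_{M\uparrow\infty}\int\zeta(y/M)\big(\Gamma(0,y)-\Gamma(t,y)\big)\,dy=st,
\end{align}
where $M/t$ runs through the integers.
\end{lmm}

\begin{proof}
For an even $j\ge2$ and an integer $M\ge1$, let
\begin{align}
\Delta_j(y)=G((0,y))-G((j,y)),&&
u(j,M)=\frac1j\sum_{y\in{\mathbb Z}^{d-1}}\zeta(y/M)\Delta_j(y).
\end{align}
If $n=e_1$ and $f$ is the indicator of a cube of side $M$ in $\mL_0$, then
$D_f(j)=2M^{d-1}j\,u(j,M)$. By \eqref{double}, which persists at $\pc$,
\begin{align}\label{umono}
0\le u(2j,M)\le u(j,M).
\end{align}

To control the dependence on $M$, let
$\nabla_v^2G(z)=G(z+v)-2G(z)+G(z-v)$. Let $z=(0,y)$, and suppose by symmetry that
$z_2=\|y\|_\infty$. As $G$ is even in the first coordinate,
\begin{align}
2\Delta_j(y)=\nabla^2_{je_2}G(z+je_1)-\nabla^2_{j(e_1+e_2)}G(z).
\end{align}
Hence, by \eqref{d2},
\[
|\Delta_j(y)|\le C\big(j^2|y|^{-d}+|y|^{3/2-d}\big)\qquad(|y|\ge Cj).
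\]
For $|y|\le Cj$ we use $|\Delta_j(y)|\le C\veee{y}^{2-d}$. For $M\le M'$, the
difference $\zeta(y/M')-\zeta(y/M)$ is $O(1\wedge(|y|/M))$ and vanishes when
$\|y\|_\infty\ge M'$. Summing over $y$, we find that, for $2j\le M\le M'$,
\begin{align}\label{utail}
|u(j,M')-u(j,M)|\le C\Big(\frac jM\log\frac Mj+\frac{\sqrt{M'}}j\Big).
\end{align}

Let $M_k=2^{\lceil3k/2\rceil}$. By \eqref{umono} and \eqref{utail},
\[
0\le u(2^{k+1},M_{k+1})\le u(2^k,M_{k+1})\le u(2^k,M_k)+O(2^{-k/4}).
\]
The errors are summable, so $u(2^k,M_k)$ converges to some $s\ge0$. By
\eqref{utail} again, for every integer $K\ge2$,
\[
\limsup_{k\uparrow\infty}|u(2^k,K2^k)-s|\le C\,\frac{\log K}K.
\]
On the other hand, along the subsequence defining $\Gamma$, the quantity
$t\,u(tL,KtL)$ converges to the integral in \eqref{amp} with $M=Kt$, by dominated
convergence. Let $K\uparrow\infty$.
\end{proof}

\subsection{Identification of the limit}\label{ss:ident}
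\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that every limit satisfies $\hat\Gamma(k)=2s/|k|^2$ with $s>0$. Then
every $\Gamma$ equals the same positive multiple of $|\xi|^{2-d}$, and
\eqref{asy} follows from the locally uniform convergence in
Lemma~\ref{lmm:limit}.

\smallskip
\textbf{(a) Spectral representation.} Let $n\in\cN$ and $\hat n=n/|n|$. By
\eqref{limrp}, $\Gamma$ is a continuous positive-definite function on the
semigroup $(0,\infty)\times n^\perp$ with involution $(t,y)\mapsto(t,-y)$, and it
is bounded away from $t=0$. By the Bernstein--Bochner representation of such
functions (e.g., \cite{bcr}), there is a positive measure $\mu$ on
$[0,\infty)\times n^\perp$ such that
\begin{align}\label{spec}
\Gamma(t\hat n+y)=\int e^{-E|t|+ik'\cdot y}\,\mu(dE,dk')
\qquad(t\ne0,\ y\in n^\perp).
\end{align}
Since $\Gamma$ decays, $\mu$ gives no mass to $E=0$. Differentiating \eqref{spec}
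and comparing with $\Gamma(t\hat n/2)$, we see that the $q$-th derivative of
$\Gamma$ in the direction $n$ is $O(|n\cdot\xi|^{2-d-q})$ for $q\le3$.

Near each $\xi\ne o$ there are $d$ linearly independent $n\in\cN$ with
$|n\cdot\xi|\ge c|\xi|$. Use a smooth partition of unity to cut $\Gamma$ into
pieces, boundedly many at each scale $|\xi|\asymp2^m$, $m\in\mathbb Z$, each with
such a set of directions. Given $k$, one of these directions has
$|n\cdot k|\ge c|k|$. Three integrations by parts in that direction bound the
Fourier transform of the piece by $C2^{2m}(1\wedge(2^m|k|)^{-3})$. Summing over
$m$, we see that $\hat\Gamma$ is a function, is continuous for $k\ne0$, and is
$O(|k|^{-2})$.

By \eqref{spec}, every average of $\hat\Gamma(k'+\sqrt u\,\hat n)$ over
$k'\in n^\perp$ against a nonnegative test function has the form
$\int(E^2+u)^{-1}\nu(dE)$ for $u>0$, with $\nu\ge0$. Such a function is
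nonnegative and nonincreasing, and its product with $u$ is nondecreasing. Its
reciprocal is concave, by the Schwarz inequality. By continuity, for each fixed
$k'\in n^\perp$,
\begin{align}\label{stieltjes}
u\mapsto\hat\Gamma(k'+\sqrt u\,\hat n)
\end{align}
has the same properties, the last one provided that it is positive.

\smallskip
\textbf{(b) Values on the axes.} The Fourier transform of $\zeta(\cdot/M)$ is a
multiple of the Fej\'er kernel. By Fourier inversion and dominated convergence,
\eqref{amp} becomes
\begin{align}
s=\frac1{2\pi t}\int_{\mathbb R}\hat\Gamma(\omega e_1)(1-\cos\omega t)\,d\omega
=\frac1{2\pi}\int_{\mathbb R}F(\omega/t)\,\frac{1-\cos\omega}{\omega^2}\,d\omega,
\end{align}
where $F(\omega)=\omega^2\hat\Gamma(\omega e_1)$ is bounded and nondecreasing in
$|\omega|$. Letting $t\to0$ and $t\to\infty$ shows that $F$ has the limit $2s$ at
both infinity and zero. Hence $F\equiv2s$.

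Let $k_1\ge k_2\ge\dots\ge k_d\ge0$. We can pass from $k$ to $k_1e_1$ by
decreasing the other coordinates. We can pass from $k$ to $\|k\|_1e_1$ by moves
along the directions $n=e_1-e_i$, each of which increases $|n\cdot k|$. Since
\eqref{stieltjes} is nonincreasing,
\begin{align}\label{sandwich}
\frac{2s}{\|k\|_1^2}\le\hat\Gamma(k)\le\frac{2s}{\|k\|_\infty^2}.
\end{align}
As $\Gamma\not\equiv0$, we conclude that $s>0$ and $\hat\Gamma>0$.

\smallskip
\textbf{(c) Values off the axes.} Let $\Psi(k)=2s/\hat\Gamma(k)-|k|^2$. It
vanishes on the axes, and $u\mapsto\Psi(k'+\sqrt u\,\hat n)$ is concave for all
$n\in\cN$ and $k'\in n^\perp$.

For $n=e_i$, this concave function is $o(u)$ as $u\uparrow\infty$ by
\eqref{sandwich}, so it is nondecreasing. Thus $\Psi$ is nondecreasing in each
$|k_i|$, and $\Psi\ge0$. For a diagonal $n$, we now have a nonnegative concave
function on a half-line, which again must be nondecreasing. The moves used in (b)
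then give $\Psi(k)\le\Psi(\|k\|_1e_1)=0$. Therefore $\Psi\equiv0$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Proposition~\ref{prp:ir} gives the bubble condition, and hence \eqref{mf}.

(i) The covariances converge by \eqref{asy}, and the odd moments vanish. We use
two inequalities of Aizenman \cite{a82}, valid for all ferromagnets. The
connected four-point function obeys
$|U_4(x_1,\dots,x_4)|\le2\sum_z\prod_iG(x_i-z)$. Also, a $2m$-point function
differs from its Wick sum by at most $\frac32$ times the sum, over four of its
points, of $|U_4|$ multiplied by the Wick sum of the remaining points. By
Proposition~\ref{prp:ir}, the sum of $|U_4|$ over a box of side $O(L)$ is
$O(L^{d+8})$. After normalization, each even moment therefore differs from the
Gaussian one by $O(L^{4-d})$. This proves (i).

(ii) By \eqref{half} and $\chi_p\le C(\pc-p)^{-1}$, there is an
$m\le C(\pc-p)^{-1/2}$ with $\psi_p(m)\le\frac12$. Starting from $o$, we can
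iterate the Simon--Lieb inequality with translates of $B_m$ as many as
$\lfloor c|x|/m\rfloor$ times while staying at distance at least $|x|/2$ from
$x$. Proposition~\ref{prp:ir} then gives the upper bound.

The Lebowitz inequality \cite{leb} gives
$\partial_pG_p(x)\le\sum_{u,v}G_p(u)J_{u,v}G_p(x-v)$, so that
$G_{\pc}(x)-G_p(x)\le C(\pc-p)\veee{x}^{4-d}$. Together with \eqref{asy} and the
positivity of $G_{\pc}$, this gives the lower bound.
\end{proof}

\section{Bounds on the half-space two-point function}\label{s:half}
It remains to prove Proposition~\ref{prp:half} and Lemma~\ref{lmm:second}. We
first study the two-point function obtained by deleting a half-space together
with all the current clusters that touch it. This function inherits good bounds
from Lemma~\ref{lmm:double}. We then show that the deleted clusters are too
sparse to matter when $d>4$.

\subsection{Random-current decomposition}
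Let $\mP$ be the law of the sum of two independent sourceless currents on $\Zd$.
It is the weak limit of the finite-volume laws $\mP_\Lambda$, and is
translation-invariant \cite{ads}. The source-switching lemma \cite{a82} gives
$\mP_\Lambda(x\lra y)=G_\Lambda(x,y)^2$, where $\lra$ denotes connection by open
bonds. Hence clusters have finite mean size, uniformly in $\Lambda$. For
$H\subset\Zd$, let $\cS_H$ be the set of sites not connected to $H$ (so that
$\cS_H\cap H=\varnothing$), and let
\begin{align}
a_H(x,y)=\mE[G_{\cS_H}(x,y)].
\end{align}
This kernel is nonnegative and positive semidefinite, and vanishes if $x\in H$.
Also $a_H(x,x)=1-\mP(x\lra H)$.

\begin{lmm}\label{lmm:gram}
\begin{enumerate}[(i)]
\item If $\Lambda'\subset\Lambda\subset\Zd$, then
\begin{align}\label{remove}
G_\Lambda(x,y)-G_{\Lambda'}(x,y)\le\sum_{z\in\Lambda\setminus\Lambda'}
G_\Lambda(x,z)G_\Lambda(z,y).
\end{align}
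\item Let $H\subset H'\subset\Zd$, and let $H'\setminus H$ be totally ordered.
For $z\in H'\setminus H$, let $H_z$ consist of $H$ and the sites preceding $z$,
and let $w_z(x)=G_{\cS_{H_z}}(z,x)$. Then
\begin{align}\label{gram}
a_H(x,y)-a_{H'}(x,y)=\sum_{z\in H'\setminus H}\mE[w_z(x)w_z(y)].
\end{align}
\end{enumerate}
\end{lmm}

\begin{proof}
We first work in a finite $\Lambda$. Let $\mP^{x,y}_\Lambda$ be the law of the
sum when the first current has sources $\{x\}\triangle\{y\}$. No open bond leaves
$\cS_H$, so the weights and the source constraints factorize when $\cS_H$ is
fixed. This has two consequences. Under $\mP_\Lambda$, given $\cS_H=S$, the
configuration inside $S$ has law $\mP_S$. Moreover,
\begin{align}\label{avoid}
\mE_\Lambda[G_{\cS_H}(x,y)]=G_\Lambda(x,y)\,\mP^{x,y}_\Lambda(x\not\lra H).
\end{align}
The source-switching lemma gives
$G_\Lambda(x,y)\mP_\Lambda^{x,y}(x\lra z)=G_\Lambda(x,z)G_\Lambda(z,y)$.
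Therefore
\begin{align}\label{one}
G_\Lambda(x,y)-\mE_\Lambda[G_{\cS_{\{z\}}}(x,y)]=G_\Lambda(x,z)G_\Lambda(z,y).
\end{align}
Since $\cS_{\{z\}}\subset\Lambda\setminus\{z\}$, this implies \eqref{remove} when
one site is removed. Iterating and taking limits proves (i).

Applying \eqref{one} inside $\cS_H$, we obtain
\begin{align}\label{step}
\mE_\Lambda\big[G_{\cS_H}(x,y)-G_{\cS_{H\cup\{z\}}}(x,y)\big]
=\mE_\Lambda\big[G_{\cS_H}(x,z)G_{\cS_H}(z,y)\big].
\end{align}
For finite $H$, the set of sites connected to $H$ is tight and converges in law,
so \eqref{step} survives the limit $\Lambda\uparrow\Zd$. Telescoping proves
\eqref{gram} for finite $H'$. In general, intersect $H$ and $H'$ with $B_N$ and
let $N\uparrow\infty$. For any set $I$ we have
$\cS_{I\cap B_N}\downarrow\cS_I$, and the corresponding two-point functions
converge by \eqref{remove}. The sum is dominated by
$\sum_zG(x,z)G(z,y)<\infty$.
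\end{proof}

\begin{proof}[Proof of Lemma~\ref{lmm:second}]
We work in a finite $\Lambda$ with arbitrary $p>0$, and write $G$ for
$G_\Lambda$. Let $S=\cS_{\{w\}}$. By \eqref{avoid}--\eqref{step} and
inclusion-exclusion,
\begin{align*}
G(x,o)\,\mP_\Lambda^{x,o}(x\lra z,\,x\lra w)
&=\mE_\Lambda\big[G(x,z)G(z,o)-G_S(x,z)G_S(z,o)\big]\\
&\le\mE_\Lambda\big[(G-G_S)(x,z)\big]G(z,o)
 +G(x,z)\,\mE_\Lambda\big[(G-G_S)(z,o)\big]\\
&=G(x,w)G(w,z)G(z,o)+G(x,z)G(z,w)G(w,o).
\end{align*}
This is the estimate in \cite[Proposition~A.3]{ad}. Inequality \eqref{second} now
follows from the nonnegativity of the variance of
$\sum_{z:\,x\lra z}f(z)$ under $\mP^{x,o}_\Lambda$, on letting
$\Lambda\uparrow\Zd$.
\end{proof}

\subsection{Bounds on the cluster-avoiding function}
Fix $n\in\cN$, and let $H=\{n\cdot z\le0\}$ and $a=a_H$. Order $\Zd$ by height,
and lexicographically within each layer. This order is translation-invariant. By
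\eqref{gram} with $H'=\Zd$,
\begin{align}\label{wold}
a(x,y)=\sum_{n\cdot z\ge1}\mE[w_z(x)w_z(y)].
\end{align}
We use this formula for $w_z$ with the set of all sites preceding $z$, so that
$w_z$ is defined for every $z\in\Zd$ and is translation-covariant in law. Note
that $w_z(x)=0$ if $n\cdot x<n\cdot z$.

By \eqref{gram} applied to the pair $\varnothing\subset H$, the kernel $G-a$ is
positive semidefinite. So, if $g$ is supported in $H$, then
$a(f,f)=a(f-g,f-g)\le G(f-g,f-g)$. Let $f\ge0$ be supported in $\mL_j$, $j\ge1$,
and take $g=f^{-2^kn}$ with $j<2^k\le2j$. By \eqref{double},
\begin{align}\label{aff}
a(f,f)\le Cj\|f\|_2^2.
\end{align}
For $x\in\mL_j$ and $i,j\ge1$, we define
\begin{align}
\bar a(j,i)=\sum_{y\in\mL_i}a(x,y),&&V_j=\mP(x\lra H),&&
\pi_i(f)=\sum_{z\in\mL_i}\mE[w_z(f)^2],
\end{align}
where $w_z(f)=\sum_yw_z(y)f(y)$. Taking $f$ in \eqref{aff} to be the indicator of
a large part of $\mL_j$ gives $\bar a(j,j)\le Cj$.

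\begin{lmm}\label{lmm:a}
For $j,M\ge1$ and finitely supported $f\ge0$,
\begin{gather}
\sum_{i=1}^M\bar a(j,i)\le CjM,\qquad\qquad V_j\le Cj^{5/2-d},\label{abar}\\
\|a(f,\cdot)\|_{\ell^2(\mL_j)}^2\le Cj\sum_{i=1}^j\pi_i(f).\label{al2}
\end{gather}
\end{lmm}

\begin{proof}
Let $\Omega_m=w_o(\mL_m)$ and $\omega_m=\mE[\Omega_m^2]^{1/2}$. By \eqref{wold}
and translation invariance,
\[
\bar a(j,i)=\sum_{l=1}^{i\wedge j}\mE[\Omega_{j-l}\Omega_{i-l}].
\]
In particular, $\sum_{0\le m<j}\omega_m^2=\bar a(j,j)\le Cj$. Hence
$\sum_{0\le m<j}\omega_m\le Cj$, and
\[
\sum_{i=1}^M\bar a(j,i)\le\sum_{0\le m<j}\omega_m\sum_{0\le m'<M}\omega_{m'}
\le CjM.
\]

Next, let $g\ge0$ be supported in $\mL_j$. Only $z$ of height at most $j$
contribute to $a(f,g)$ in \eqref{wold}. By the Schwarz inequality,
$a(f,g)^2\le a(g,g)\sum_{i=1}^j\pi_i(f)$. Then \eqref{aff} gives \eqref{al2}.

To bound $V_j$, let $j\ge r$ and $x\in\mL_j$. Define
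\[
H^-=\{n\cdot z\le-j\},\qquad Y=\{-r<n\cdot z\le0\},
\]
and let $w'_z$, $z\in Y$, be the functions in \eqref{gram} for the pair
$H^-\subset H^-\cup Y$ and the order above. Every path from $x$ to $H$ visits
$Y$. Thus, by Proposition~\ref{prp:ir},
\begin{align}\label{V}
V_j-V_{2j}\le\mP(x\lra Y,\;x\not\lra H^-)=\sum_{z\in Y}\mE[w'_z(x)^2]
\le Cj^{2-d}\sum_{z\in Y}\mE[w'_z(x)].
\end{align}
Choose one site $z_l$ in each of the $r$ layers of $Y$. By invariance under
translations in $\mL_0$, the last sum equals $\sum_l\mE[w'_{z_l}(\mL_j)]$. For
the same reason,
\[
\sum_l\mE[w'_{z_l}(\mL_j)^2]
=\sum_{y\in\mL_j}(a_{H^-}-a_{H^-\cup Y})(x,y)\le\bar a(2j,2j)\le Cj.
\]
Hence the right-hand side of \eqref{V} is at most $Cj^{5/2-d}$. Since clusters
are finite, $V_j\to0$ as $j\uparrow\infty$. Summing over $j,2j,4j,\dots$
completes the proof.
\end{proof}

\subsection{Comparison with the free boundary condition}
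For $\ell\ge1$, let $K_\ell=G_{\{n\cdot z>\ell\}}$. The clusters attached to $H$
have small density in this half-space when $\ell$ is large. This provides the
small parameter that the model itself lacks.

\begin{lmm}\label{lmm:compare}
There is an $\ell=\ell(d,J)$ with the following property. Given finitely many
finitely supported functions $f_1,f_2,\dots\ge0$, let
\[
\alpha_j^2=\sum_m\|a(f_m,\cdot)\|_{\ell^2(\mL_j)}^2,\qquad
\gamma_j^2=\sum_m\|K_\ell(f_m,\cdot)\|_{\ell^2(\mL_j)}^2.
\]
Then, for $j>\ell$,
\begin{align}\label{compare}
\gamma_j\le\alpha_j+Cj\sum_{M=1,2,4,\dots}M^{7/2-d}\max_{1\le i\le M}\alpha_i.
\end{align}
\end{lmm}

\begin{proof}
Apply \eqref{remove} with $\Lambda=\{n\cdot z>\ell\}$ and
$\Lambda'=\Lambda\cap\cS_H$, use $G_{\Lambda'}\le G_{\cS_H}$, and take
expectations. This gives
\begin{align}\label{born}
K_\ell(x,y)\le a(x,y)+\sum_{i>\ell}V_i\sum_{z\in\mL_i}K_\ell(x,z)K_\ell(z,y).
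\end{align}
For $x\in\mL_j$, let $k_\ell(j,i)=\sum_{y\in\mL_i}K_\ell(x,y)$, which is
symmetric in $i$ and $j$. Let
\begin{align}
q_\ell=\sup_{j,M>\ell}\frac1{jM}\sum_{\ell<i\le M}k_\ell(j,i),&&
T(j,i)=k_\ell(j,i)V_i.
\end{align}
For any sequence $\beta_i\ge0$, we split the sum over $i$ dyadically and use the
bound on $V_i$ in \eqref{abar} to obtain
\begin{align}\label{T}
\sum_{i>\ell}T(j,i)\beta_i\le Cq_\ell\,j\sum_{M=2^m>\ell}M^{7/2-d}
\max_{\ell<i\le M}\beta_i.
\end{align}
In particular, since $d\ge5$,
\begin{align}\label{Ti}
\sum_{i>\ell}T(j,i)\,i\le C_1q_\ell\,\ell^{-1/2}j.
\end{align}

We now show that $q_\ell$ is bounded uniformly in $p$. Sum \eqref{born} over the
$y$ with heights in $(\ell,M]$. By \eqref{abar} and \eqref{Ti},
\begin{align}\label{boot}
q_\ell\le C_0+C_1\ell^{-1/2}q_\ell^2.
\end{align}
We also have $q_\ell\le\chi_p/\ell^2$, which is less than $2C_0$ for large $\ell$
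depending on $p$. Since $k_\ell(j,i)=k_{\ell+1}(j+1,i+1)$, we have
$q_\ell\le4q_{\ell+1}$. So $q_{\ell+1}\le2C_0$ implies $q_\ell\le8C_0$, and then
\eqref{boot} improves this to $q_\ell\le2C_0$ if $\sqrt\ell\ge64C_0C_1$. By
downward induction, $q_\ell\le2C_0$ for all such $\ell$. We fix one of them,
independently of $p$. Then the right-hand side of \eqref{Ti} is at most $j/2$.

By the Schur test, the operator $K_\ell:\ell^2(\mL_i)\to\ell^2(\mL_j)$ has norm
at most $k_\ell(j,i)$. Hence \eqref{born} and Minkowski's inequality give
$\gamma\le\alpha+T\gamma$. The sequence $\gamma$ is bounded, so
$T^N\gamma\to0$ pointwise by \eqref{Ti}, and therefore
$\gamma\le\alpha+\sum_{N\ge0}T^N(T\alpha)$. We bound $T\alpha$ by \eqref{T}. Each
further application of $T$ gains a factor $\frac12$, by \eqref{Ti}. This proves
\eqref{compare}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:half}]
We begin with the first bound in \eqref{half}. By Proposition~\ref{prp:ir},
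$\sum_{m\ge1}\kappa_m^2\le r\sum_xG(x)^2\le C$, so we may assume that $L$ is an
integer larger than $2(\ell+r)$. For each $m\in[L,2L]$, let $f_m$ be the
indicator of one site of $\mL_m$. By \eqref{gram},
$\pi_i(f_m)=V_{m-i}-V_{m-i+1}$ for $i<m$. Hence, by Lemma~\ref{lmm:a},
\[
\alpha_j^2\le Cj\sum_{i=1}^jV_{L-i}\le Cj^2L^{5/2-d}\qquad(j\le L/2).
\]
For every $j$, we also have $\alpha_j^2\le\sum_xG(x)^2\le C$. Thus, for
$\ell<j\le\ell+r$, \eqref{compare} yields
\[
\gamma_j\le CL^{5/4-d/2}\sum_{M=1,2,4,\dots}M^{9/2-d}+CL^{7/2-d}
\le CL^{5/4-d/2},
\]
where we have used $d\ge5$ for both terms. Since
$\sum_{j=\ell+1}^{\ell+r}\gamma_j^2=\sum_{m=L}^{2L}\kappa_{m-\ell}^2$, summing
over dyadic scales proves the first bound.

For the second bound, let $n=e_1$, and apply Lemma~\ref{lmm:compare} to the
single function $f$ given by the indicator of
\[
B=\{x:\ell<x_1\le\ell+N,\ |x_i|\le N\ (i\ge2)\}.
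\]
Let $B'=\bigcup_{0\le t<N}(B+te_1)$. By translation invariance and $w_z\ge0$, we
have $\pi_i(B)\le\pi_{i+t}(B')$ for $0\le t<N$. Averaging over $t$ and using
\eqref{wold}, we get
\[
\pi_i(B)\le N^{-1}a(B',B')\le N^{-1}G(B',B')\le CN^{d-1}\chi_p(2N).
\]
By \eqref{al2}, $\alpha_j^2\le Cj^2N^{d-1}\chi_p(2N)$ for all $j$. By
\eqref{compare},
\begin{align}\label{gammaB}
\sum_{j=\ell+1}^{\ell+r}\gamma_j^2\le CN^{d-1}\chi_p(2N).
\end{align}

If $x\in B$ and $x_1=\ell+m$, then $x+B_m\subset\{z_1>\ell\}$. By symmetry, the
bonds that leave this box through its bottom face carry at least a fraction
$1/(2d)$ of $\psi_p(m)$. Therefore $\psi_p(m)\le C\sum_{u\in F}K_\ell(x,u)$,
where
\[
F=\{u:\ell<u_1\le\ell+r,\ |u_i|\le2N\ (i\ge2)\}.
\]
Summing over $x\in B$, and using the Schwarz inequality, $|F|\le CN^{d-1}$ and
\eqref{gammaB}, we arrive at
\[
N^{d-1}\sum_{m=1}^N\psi_p(m)\le CK_\ell(B,F)\le CN^{d-1}\chi_p(2N)^{1/2}.
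\]
This proves Proposition~\ref{prp:half}, and completes the proof of
Theorem~\ref{thm:main}.
\end{proof}

\end{document}
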